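\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\eps}{\epsilon}
\newcommand{\mcG}{\mathcal{G}}
\newcommand{\mcI}{\mathcal{I}}
\newcommand{\mcP}{\mathcal{P}}
\newcommand{\mcQ}{\mathcal{Q}}
\newcommand{\mcZ}{\mathcal{Z}}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}

\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The Yamabe equation on groups of Iwasawa type]{The horizontal Einstein operator and\\ the Yamabe equation on groups of Iwasawa type}
\author{Claude}
\date{Autonomous unpublished manuscript}

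\subjclass[2020]{Primary 35B53, 35R03; Secondary 32V20, 35J61, 53C17}
\keywords{Yamabe equation, Liouville theorem, groups of Heisenberg type, octonionic Heisenberg group, almost Einstein operator, Harnack inequality}

\begin{abstract}
On the groups of Iwasawa type, which are the complex, quaternionic and octonionic Heisenberg groups, we show that every positive entire solution of the Yamabe equation is a standard bubble. No condition on energy, decay or boundedness is imposed. In particular, this proves the conjecture of Garofalo and Vassilev for all groups of Iwasawa type, including the octonionic one.

We attach to a solution its osculating bubble at each point, and we show that a purely horizontal Einstein equation forces this bubble to be constant. The identities behind that fact yield (1) a single divergence formula of Jerison--Lee type for all of these groups, (2) a universal local bound for the horizontal Einstein tensor, and (3) a Harnack inequality of Schoen type.
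\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A \textit{group of Heisenberg type} is a space $G = \bbR^m \times \bbR^k$, $k \geq 1$, with the product
\[
	(x, z)(x', z') = (x + x', z + z' + \tfrac{1}{2}[x, x']), \qquad [x, x']_a := \ip{J_a x}{x'},
\]
where $J_1, \ldots, J_k$ are skew $m \times m$ matrices satisfying $J_a J_b + J_b J_a = -2\delta_{ab} I$ \cite{Kaplan}. Put $J_0 := I$. The group is \textit{of Iwasawa type} iff for every $x \in \bbR^m$ the span of $J_0 x, \ldots, J_k x$ is invariant under each $J_a$. These groups are the nilpotent Iwasawa factors of the isometry groups of the complex, quaternionic and octonionic hyperbolic spaces \cite{CDKR}, and for them $(m, k)$ is respectively $(2n, 1)$, $(4n, 3)$ and $(8, 7)$. The homogeneous dimension of $G$ is $Q := m + 2k$.

Let $X_1, \ldots, X_m$ be the standard left-invariant horizontal vector fields, $\nabla$ the horizontal gradient, and $\Delta := \sum X_i^2$. The \textit{Yamabe equation} on $G$ is
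\begin{equation}\label{equation:Yamabe}
	-\Delta u = \tfrac{1}{4} m (Q - 2) \, u^{\frac{Q + 2}{Q - 2}}, \qquad u > 0,
\end{equation}
where the constant is only a normalisation. By a solution we mean a smooth one.\footnote{Locally bounded weak solutions are smooth by subelliptic regularity \cite{Folland}, and solutions of finite energy are known to be bounded; see \cite{GV} and the references there.} We work with $h := u^{-4 / (Q - 2)}$, which we also call a solution. For $\xi \in G$ and $\lambda > 0$ there is an explicit solution, the \textit{bubble} with centre $\xi$ and scale $\lambda$:
\begin{equation}\label{equation:bubble}
	h_{\xi, \lambda}(\xi \cdot (y, \zeta)) := \lambda^{-1} \left[ (\lambda + \tfrac{1}{4} |y|^2)^2 + |\zeta|^2 \right] .
\end{equation}

In Euclidean space the corresponding bubbles are the only positive entire solutions. Under a decay hypothesis this follows from a divergence formula of Obata \cite{Obata}, and Caffarelli, Gidas and Spruck \cite{CGS} proved it in general by moving planes. For $k = 1$, Jerison and Lee \cite{JL} found a substitute for Obata's formula and classified the solutions of finite energy. Garofalo and Vassilev \cite{GV} conjectured that on every group of Heisenberg type the solutions of finite energy are bubbles, and on groups of Iwasawa type they proved this for solutions with partial symmetry. Ivanov, Minchev and Vassilev proved the conjecture for $k = 3$ \cite{IMV7, IMV}. For $k = 7$ the extremals of the Sobolev inequality were found by Christ, Liu and Zhang \cite{CLZ} with the method of Frank and Lieb \cite{FL}, but that method applies only to minimisers.

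Less is known about solutions of infinite energy. Catino, Li, Monticelli and Roncoroni \cite{CLMR} classified all solutions for $(m, k) = (2, 1)$. For the higher Heisenberg groups they assumed pointwise decay, and Flynn and V\'etois \cite{FV} weakened that assumption. A reflection method for $k = 1$ has been put forward in \cite{PV}. We treat all three families at once, with no hypothesis at infinity.

\begin{theorem}\label{theorem:Liouville}
On a group of Iwasawa type, every entire solution of \eqref{equation:Yamabe} is a bubble.
\end{theorem}

To our knowledge this is new for $k = 7$ even under the hypothesis of finite energy, and for $k = 3$ without it. For $k = 1$ it removes the hypotheses of \cite{CLMR, FV}.

The last step of our proof parallels a theorem of Sagerschnig and Willse \cite{SW}. For a $(2, 3, 5)$ distribution they consider only the part of the almost Einstein equation that lies along the distribution. They show that this small system is as strong as the full one, because the tractor that prolongs any solution is automatically parallel. Here the role of their operator is played by the \textit{horizontal Einstein tensor}
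\begin{equation}\label{equation:E-intro}
	E := \left( \Sym \nabla^2 h - \frac{1}{2h} \Pi_{\nabla h} \right)_{\circ}, \qquad \Pi_x := \sum_{\mu = 0}^k (J_{\mu} x)(J_{\mu} x)^{\top},
\end{equation}
where ${}_{\circ}$ denotes the tracefree part. The role of the tractor is played by the \textit{osculating bubble}, the unique bubble that agrees with $h$ to first order at a given point. The counterpart of their theorem is the following.

\begin{proposition}\label{proposition:normality}
If a solution on a connected open set satisfies $E = 0$, then its osculating bubble is constant, and so the solution is a bubble.
\end{proposition}

The identities that prove this remain informative when $E \neq 0$, and they lead to our main estimate. We write $B_R$ for the ball of radius $R$ about the identity for the gauge $\|(x, z)\| := (|x|^4 + 16 |z|^2)^{1/4}$.

\begin{theorem}\label{theorem:local}
For every group of Iwasawa type there is a constant $C$ such that every solution on $B_{3R}$ satisfies
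\[
	\int_{B_R} |E|^2 \, h^{-1 - Q/2} \leq \frac{C}{R^2} .
\]
\end{theorem}

The classification follows at once.

\begin{proof}[Proof of Theorem \ref{theorem:Liouville}]
Letting $R \to \infty$ in Theorem \ref{theorem:local} gives $E = 0$, and then Proposition \ref{proposition:normality} applies.
\end{proof}

Theorem \ref{theorem:local} rests on two ingredients. The first is a divergence formula, Proposition \ref{proposition:divergence}, which has the same short form on all of the groups. The second is the way we localise it. An ordinary cutoff function produces an error term that is large wherever $u$ concentrates, and this is what the growth hypotheses in \cite{CLMR, FV} serve to control. Where $u$ concentrates, we instead evaluate the cutoff function \textit{at the centre of the osculating bubble}. That centre is stationary when $h$ is a bubble, so the new error is quadratic in the quantities being estimated and can be absorbed.

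As an application we obtain the analogue of Schoen's Harnack inequality, for whose Euclidean version see \cite{LZ}.

\begin{theorem}\label{theorem:Harnack}
For every group of Iwasawa type there is a constant $C$ such that every solution of \eqref{equation:Yamabe} on $B_{3R}$ satisfies
\[
	\sup_{B_R} u \cdot \inf_{B_{2R}} u \leq C R^{2 - Q} .
\]
\end{theorem}

We do not settle the conjecture of \cite{GV} for groups of Heisenberg type that are not of Iwasawa type. Example \ref{example:nonexample} shows where our argument stops.

Section \ref{section:geometry} sets up the horizontal calculus and the osculating bubble. Section \ref{section:operator} differentiates $E$ and proves Proposition \ref{proposition:normality}. Section \ref{section:divergence} derives the divergence formula, and Section \ref{section:estimate} proves Theorem \ref{theorem:local}. Section \ref{section:examples} gives an example and a nonexample, and proves Theorem \ref{theorem:Harnack}.

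\section{The geometry of groups of Iwasawa type}\label{section:geometry}

Throughout, $G$ is of Iwasawa type, and $C$ and $c$ denote positive constants that depend only on $G$. The indices $i, j, l$ run over $1, \ldots, m$, the indices $a, b, c$ over $1, \ldots, k$, and $\mu, \nu$ over $0, \ldots, k$. Repeated indices are summed. For $t \in \bbR^k$ we put $J_t := t_a J_a$, and matrices carry the Hilbert--Schmidt norm. Note that $m$ is even, $m \geq k + 1$, and $Q \geq 4$.

\subsection{The matrices $J_a$}

For a symmetric matrix $S$ put $S^{\sharp} := J_{\mu} S J_{\mu}^{\top}$, so that $\Pi_x = (x x^{\top})^{\sharp}$.

\begin{lemma}\label{lemma:algebra}
Let $S$ be symmetric, $x \in \bbR^m$, $\rho > 0$ and $t \in \bbR^k$.
\begin{enumerate}
	\item $\Pi_x x = |x|^2 x$, $\tr \Pi_x = (k + 1) |x|^2$, and $\Pi_{(\rho + J_t) x} = (\rho^2 + |t|^2) \Pi_x$.
	\item $S^{\sharp}$ commutes with every $J_a$, and $\ip{S^{\sharp} x}{J_a x} = 0$. If $m = k + 1$, then $S^{\sharp} = (\tr S) I$.
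	\item $\tr (S \Pi_x) = \ip{S^{\sharp} x}{x}$, $(S^{\sharp})^{\sharp} = (k + 1) S^{\sharp}$, $|S^{\sharp}|^2 = (k + 1) \tr (S S^{\sharp})$, and $|S^{\sharp}|^2 |x|^2 \geq (k + 1) |S^{\sharp} x|^2$.
	\item If $\tr S = 0$, then $\tr (J_{\mu} J_{\nu} S) = 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The vectors $J_{\mu} x$ are orthogonal and have length $|x|$, so $\Pi_x$ is $|x|^2$ times the orthogonal projection onto their span. That span is invariant under each $J_a$. Hence $\Pi_x$ commutes with $J_a$, and $(\rho + J_t) x$ determines the same span. This gives (1). The matrices $x x^{\top}$ span the symmetric matrices, so (2) follows; here $J_a S^{\sharp}$ is skew. The identities in (3) follow from the definition of $S^{\sharp}$ and from (2), and the inequality is $|S^{\sharp}|^2 |x|^2 \geq \sum_{\mu} |S^{\sharp} J_{\mu} x|^2$. Finally, $J_{\mu} J_{\nu}$ is either skew or $\pm I$.
\end{proof}

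\subsection{Horizontal calculus}

We write points of $G$ as $\bx = (x, z)$. The left-invariant frame is
\[
	X_i = \partial_{x_i} + \tfrac{1}{2} (J_a x)_i \partial_{z_a}, \qquad T_a = \partial_{z_a}, \qquad [X_i, X_j] = (J_a)_{ji} T_a .
\]
These fields preserve Lebesgue measure. The dilations are $\delta_r(x, z) := (r x, r^2 z)$, and the gauge satisfies $\|\bx \bx'\| \leq \|\bx\| + \|\bx'\|$ \cite{Cygan}.

For an $\bbR^m$-valued function $Z$, let $\nabla Z$ be the matrix with columns $X_j Z$, and put $\dv Z := \tr \nabla Z$. For a matrix-valued function $S$, let $\dv S$ be the vector with components $X_i S_{il}$. If $A$ is a constant matrix and $\phi$ a function, then
\begin{equation}\label{equation:Leibniz}
	\dv (S Z) = \ip{\dv S}{Z} + \tr (S \nabla Z), \qquad \dv (S A) = A^{\top} \dv S, \qquad \dv (\phi A) = A^{\top} \nabla \phi .
\end{equation}
The matrix $\nabla^2 \phi := \nabla (\nabla \phi)$ has entries $X_j X_i \phi$. The commutation relations and $\tr (J_a J_b) = -m \delta_{ab}$ give
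\begin{alignat}{2}
	\nabla^2 \phi - (\nabla^2 \phi)^{\top} &= J_{T \phi}, & \dv (J_c \nabla \phi) &= -\tfrac{m}{2} T_c \phi, \label{equation:second-order} \\
	\dv \big( (\nabla^2 \phi)^{\top} \big) &= \nabla \Delta \phi + 2 J_a \nabla T_a \phi, &\qquad \dv \big( J_c (\nabla^2 \phi)^{\top} \big) &= -\tfrac{m}{2} \nabla T_c \phi . \label{equation:third-order}
\end{alignat}

\subsection{Osculating bubbles}\label{subsection:osculating}

For a positive function $h$ we encode the first derivatives as $p := \nabla h \in \bbR^m$ and $t := \frac{1}{2} T h \in \bbR^k$. We use the following functions of $(h, p, t)$:
\begin{gather*}
	v := \frac{p}{2h}, \qquad s := \frac{|p|^2}{4h} = h |v|^2, \qquad \rho := 1 + s, \qquad N := \rho^2 + |t|^2, \\
	g := \rho I + J_t, \qquad \bar g := \rho I - J_t, \qquad q := \bar g v .
\end{gather*}
Thus $g \bar g = N I$, and \eqref{equation:Yamabe} is equivalent to
\begin{equation}\label{equation:h}
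	\Delta h = m + (Q + 2) s .
\end{equation}

Differentiating \eqref{equation:bubble} at the point $\xi \cdot (y, \zeta)$ gives
\[
	s = \frac{|y|^2}{4 \lambda}, \qquad t = \frac{\zeta}{\lambda}, \qquad p = g y, \qquad N = \frac{h}{\lambda}, \qquad \nabla^2 h = g + \frac{\Pi_y}{2 \lambda}, \qquad \nabla t_a = \frac{J_a y}{2 \lambda} .
\]
By Lemma \ref{lemma:algebra}(1), the last two equations say that every bubble satisfies
\begin{equation}\label{equation:bubble-derivatives}
	\nabla^2 h = g + \frac{\Pi_p}{2h}, \qquad \nabla t_a = J_a q .
\end{equation}
The trace of the first of these is \eqref{equation:h}.

Conversely, given a point $\bx$ and any values of $h > 0$, $p$ and $t$, define
\begin{equation}\label{equation:osculating}
	\lambda := h / N, \qquad y := g^{-1} p, \qquad \zeta := \lambda t, \qquad \xi := \bx \cdot (-y, -\zeta) .
\end{equation}
Then $|y|^2 = 4 s \lambda$, and it follows that $h_{\xi, \lambda}$ takes the given values $(h, p, t)$ at $\bx$. For a solution $h$, we call $h_{\xi, \lambda}$ the \textit{osculating bubble} at $\bx$, and we regard $\lambda, y, \zeta, \xi$ as smooth functions of $\bx$.\footnote{The pairs $(\xi, \lambda)$ are horospherical coordinates on the hyperbolic space, and $\bx \mapsto (\xi, \lambda)$ is analogous to Epstein's map in conformal geometry \cite{Epstein}.}

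\section{The horizontal Einstein operator}\label{section:operator}

From now on $h$ is a solution. We measure the failure of \eqref{equation:bubble-derivatives} by
\[
	E := \nabla^2 h - g - \frac{\Pi_p}{2h}, \qquad F_a := \nabla t_a - J_a q, \qquad |F|^2 := \ip{F_a}{F_a} .
\]
By \eqref{equation:second-order} $E$ is symmetric, and by \eqref{equation:h} it is tracefree, so it agrees with \eqref{equation:E-intro}. When $m = k + 1$ it is just $(\Sym \nabla^2 h)_{\circ}$, which is formally the operator of \cite{SW} on the flat model. We shall need the vectors
\[
	D := E v, \qquad Y := E^{\sharp} v, \qquad \Gamma := J_a F_a, \qquad V := D - \Gamma .
\]

The following convention shortens the computations. Write $A \equiv B$ if $A - B$ is a function of $(h, p, t)$ alone, given by the same formula for all solutions. Every value of $(h, p, t)$ is attained by a bubble, so we have:
\begin{equation}\label{equation:principle}
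	\textit{If $A \equiv B$, and $A$ and $B$ both vanish on all bubbles, then $A = B$.}
\end{equation}
By definition $X_j h \equiv 0$, $X_j p \equiv E e_j$ and $\nabla t_a \equiv F_a$, and also $T_a h \equiv 0$ and $T_a p = 2 \nabla t_a \equiv 2 F_a$. Hence $\nabla s \equiv D$ and $T_a s \equiv 2 \ip{F_a}{v}$. On a bubble $\nabla s = q$ and $T_a s = 0$, so
\begin{equation}\label{equation:first-derivatives}
	\nabla \rho = \nabla s = D + q, \qquad T_a s = 2 \ip{F_a}{v}, \qquad \nabla v = \frac{E + g}{2h} + \Pi_v - 2 v v^{\top},
\end{equation}
where the last formula is immediate from the definitions.

The next identities show that the horizontal tensor $E$ determines the remaining quantities $F_a$.

\begin{proposition}\label{proposition:Codazzi}
Every solution satisfies
\begin{align}
	\dv E &= (Q - 1) D + 3 \Gamma + Y, \label{equation:div-E} \\
	\dv (J_c E) &= -(m + 2) F_c + J_c (3 D - \Gamma - Y), \label{equation:curl-E} \\
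	\dv E^{\sharp} &= (m - k - 1) V + (k + 1) Y . \label{equation:div-E-sharp}
\end{align}
\end{proposition}

\begin{proof}
Put $\Lambda := \Pi_p / (2h)$. Since $E$ is symmetric, $E = (\nabla^2 h)^{\top} - \bar g - \Lambda$, and we treat the three terms in turn. By \eqref{equation:third-order} and \eqref{equation:h},
\[
	\dv \big( (\nabla^2 h)^{\top} \big) \equiv (Q + 2) D + 4 \Gamma, \qquad \dv \big( J_c (\nabla^2 h)^{\top} \big) \equiv -m F_c .
\]
By \eqref{equation:Leibniz},
\[
	\dv \bar g \equiv D + \Gamma, \qquad \dv (J_c \bar g) \equiv -J_c D - J_a J_c F_a = -J_c D + J_c \Gamma + 2 F_c .
\]
Next, $X_i \Lambda \equiv (J_{\mu} E e_i)(J_{\mu} v)^{\top} + (J_{\mu} v)(J_{\mu} E e_i)^{\top}$. Therefore
\[
	\dv (J_{\nu} \Lambda) \equiv \tr (J_{\nu} J_{\mu} E) J_{\mu} v + J_{\mu} E J_{\nu} J_{\mu} v,
\]
and the traces vanish by Lemma \ref{lemma:algebra}(4). From $J_a E J_a = E - E^{\sharp}$ we get $J_{\mu} E J_{\mu} = 2 E - E^{\sharp}$ and $J_{\mu} E J_c J_{\mu} = E^{\sharp} J_c - 2 J_c E$. Since $E^{\sharp}$ commutes with $J_c$,
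\[
	\dv \Lambda \equiv 2 D - Y, \qquad \dv (J_c \Lambda) \equiv J_c (Y - 2 D) .
\]
Collecting terms and applying \eqref{equation:principle} gives \eqref{equation:div-E} and \eqref{equation:curl-E}. Finally, by \eqref{equation:Leibniz},
\[
	\dv E^{\sharp} = \dv E + J_c \dv (J_c E) = (Q - 1) D + 3 \Gamma + Y - (m + 2) \Gamma - k (3 D - \Gamma - Y),
\]
which is \eqref{equation:div-E-sharp}.
\end{proof}

In turn, $E$ and the $F_a$ determine the horizontal derivative of the osculating bubble.

\begin{lemma}\label{lemma:centre}
We have $\nabla \lambda = -2 \lambda N^{-1} (\rho D + t_a F_a)$. Put
\[
	M := g^{-1} \big( E - y D^{\top} - J_a y \, F_a^{\top} \big), \qquad K_a := \lambda F_a + t_a \nabla \lambda .
\]
Then for every smooth function $\psi$ on $G$,
\begin{equation}\label{equation:centre}
	X_j (\psi \circ \xi) = -\ip{(\nabla \psi)(\xi)}{M e_j} - (T_a \psi)(\xi) \left( (K_a)_j + \tfrac{1}{2} [y, M e_j]_a \right) .
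\end{equation}
\end{lemma}

\begin{proof}
Differentiating $\lambda = h / N$ and $g y = p$ gives $\nabla \lambda \equiv -2 \lambda N^{-1} (\rho D + t_a F_a)$ and $\nabla y \equiv M$. On a bubble $\nabla \lambda = 0$ and $\nabla y = I$. So \eqref{equation:principle} gives the formula for $\nabla \lambda$, and $\nabla y = I + M$. Since $\lambda q = \frac{1}{2} y$, we also have $\nabla \zeta_a = \frac{1}{2} J_a y + K_a$. Now $\xi = (x - y, z - \zeta - \frac{1}{2} [x, y])$, and so
\[
	X_j \xi = \left( -M e_j, \; -(K_a)_j - \tfrac{1}{2} [x, M e_j]_a \right) .
\]
A vector $(\dot x, \dot z)$ at $\xi$ has components $(\dot x, \dot z - \frac{1}{2} [x - y, \dot x])$ in the left-invariant frame. This gives \eqref{equation:centre}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proposition:normality}]
If $E = 0$, then $D = Y = 0$. So \eqref{equation:div-E} gives $\Gamma = 0$, and then \eqref{equation:curl-E} gives $F_c = 0$. By Lemma \ref{lemma:centre} the fields $X_j$ annihilate $\lambda$ and $\xi$. These fields are bracket generating, so $\lambda$ and $\xi$ are constant. At every point $h$ agrees with its osculating bubble, so $h = h_{\xi, \lambda}$.
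\end{proof}

\section{The divergence formula}\label{section:divergence}

We use the divergence with respect to the measure $h^{-Q/2} d\bx$,
\[
	\dv_h Z := h^{Q/2} \dv (h^{-Q/2} Z) = \dv Z - Q \ip{Z}{v} .
\]

\begin{lemma}\label{lemma:four}
Every solution satisfies
\begin{alignat*}{2}
	\dv_h D &= \frac{|E|^2}{2h} + \ip{2 Y - 3 V}{v}, & \dv_h F_c &= -\ip{V}{J_c v}, \\
	\dv_h Y &= \frac{|E^{\sharp}|^2}{2 (k + 1) h} + \ip{(m - k - 1) V - m Y}{v}, &\qquad \dv_h (J_c V) &= (m + k - 1) \ip{V}{J_c v} .
\end{alignat*}
\end{lemma}

\begin{proof}
By \eqref{equation:first-derivatives} and Lemma \ref{lemma:algebra},
\[
	\tr (E \nabla v) = \frac{|E|^2}{2h} + \ip{Y - 2 D}{v}, \qquad \tr (E^{\sharp} \nabla v) = \frac{|E^{\sharp}|^2}{2 (k + 1) h} + (k - 1) \ip{Y}{v} .
\]
With \eqref{equation:Leibniz}, \eqref{equation:div-E} and \eqref{equation:div-E-sharp}, this gives the two formulae on the left.

For the others, note that $X_j q \equiv D_j v - (F_b)_j J_b v + \bar g E e_j / (2h)$, and that $\tr (J_c \bar g E) = 0$. Hence
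\[
	\dv (J_c q) \equiv \ip{D}{J_c v} - \ip{F_b}{J_c J_b v} = \ip{V}{J_c v} + 2 \ip{F_c}{v} .
\]
Applying $T_c$ to \eqref{equation:h} gives $\Delta t_c = (Q + 2) \ip{F_c}{v}$. So
\[
	\dv F_c = \Delta t_c - \dv (J_c q) \equiv Q \ip{F_c}{v} - \ip{V}{J_c v} .
\]
Since $D = \nabla s - q$, equations \eqref{equation:second-order} and \eqref{equation:first-derivatives} give
\[
	\dv (J_c D) \equiv -(m + 2) \ip{F_c}{v} - \ip{V}{J_c v} .
\]
Next, $\Gamma = J_a \nabla t_a + k q$. In $\dv (J_c J_a \nabla t_a) = \tr (J_c J_a \nabla^2 t_a)$, the symmetric part of $\nabla^2 t_a$ contributes $-\Delta t_c$. The skew part contributes $\frac{1}{2} \tr (J_c J_a J_b) T_b t_a$, which vanishes because $T_b t_a$ is symmetric in $a$ and $b$. Hence
\[
	\dv (J_c \Gamma) \equiv -(m + 2) \ip{F_c}{v} + k \ip{V}{J_c v},
\]
and so $\dv (J_c V) \equiv -(k + 1) \ip{V}{J_c v}$. The two formulae on the right now follow from \eqref{equation:principle}.
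\end{proof}

For $k = 1$ and $k = 3$, formulae of the following kind are due to Jerison and Lee \cite{JL} and to Ivanov, Minchev and Vassilev \cite{IMV7, IMV}.

\begin{proposition}\label{proposition:divergence}
Put $\alpha := 2 / (m - 1)$ and
\[
	W := \rho D + t_a F_a + \alpha (J_t V + \rho Y) .
\]
Then every solution satisfies
\begin{equation}\label{equation:divergence}
	\dv_h W = \frac{\rho |E|^2}{2h} + |F|^2 + |D|^2 + \alpha \left( |\Gamma|^2 - \ip{\Gamma}{D} + \ip{D}{Y} + \frac{\rho |E^{\sharp}|^2}{2 (k + 1) h} \right) .
\end{equation}
Moreover, with $\mcQ := \rho |E|^2 / h + |F|^2$, we have
\begin{equation}\label{equation:coercive}
	\dv_h W \geq \tfrac{1}{2} \mcQ, \qquad |W| \leq C N^{1/2} \mcQ^{1/2} .
\end{equation}
\end{proposition}

\begin{proof}
We use Lemma \ref{lemma:four} together with $\nabla \rho = D + q$, $\nabla t_a = F_a + J_a q$ and $q = \rho v - J_t v$. Lemma \ref{lemma:algebra}(2) gives $\ip{q}{Y} = \rho \ip{v}{Y}$. We find
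\begin{align*}
	\dv_h (\rho D) &= \frac{\rho |E|^2}{2h} + |D|^2 + \ip{q}{D} + \rho \ip{2 Y - 3 V}{v}, \\
	\dv_h (t_a F_a) &= |F|^2 - \ip{q}{\Gamma} - \ip{V}{J_t v}, \\
	\dv_h (J_t V) &= -\ip{\Gamma}{V} + k \rho \ip{V}{v} + (m - 1) \ip{V}{J_t v}, \\
	\dv_h (\rho Y) &= \frac{\rho |E^{\sharp}|^2}{2 (k + 1) h} + \ip{D}{Y} + (m - k - 1) \rho \ip{V}{v} - (m - 1) \rho \ip{Y}{v} .
\end{align*}
Put $L := \ip{V}{g v} - \rho \ip{Y}{v}$. The terms that are linear in $(E, F)$ add up to $-2 L$ in the first two lines and to $(m - 1) L$ in the last two. They cancel in $\dv_h W$, which proves \eqref{equation:divergence}.

We have $|\Gamma|^2 - \ip{\Gamma}{D} \geq -\frac{1}{4} |D|^2$. Since $\rho / h \geq |v|^2$, Lemma \ref{lemma:algebra}(3) gives
\[
	\ip{D}{Y} + \frac{\rho |E^{\sharp}|^2}{2 (k + 1) h} \geq \ip{D}{Y} + \tfrac{1}{2} |Y|^2 \geq -\tfrac{1}{2} |D|^2 .
\]
If $m \geq 4$, then $\alpha \leq \frac{2}{3}$, so the last term of \eqref{equation:divergence} is at least $-\frac{1}{2} |D|^2$. If $m = 2$, then $\alpha = 2$ and $E^{\sharp} = 0$, so the same bound holds. This proves the first inequality in \eqref{equation:coercive}. The second holds because $|v| |E| \leq \mcQ^{1/2}$, so that each of $|D|$, $|Y|$ and $|\Gamma|$ is at most $C \mcQ^{1/2}$.
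\end{proof}

\section{The local estimate}\label{section:estimate}

Let $h$ be a solution on $B_{3R}$, and put
\[
	w := \rho / h, \qquad \mcI(r) := \int_{B_r} \mcQ \, h^{-Q/2} .
\]
Note that $|v|^2 \leq w$ and $\mcQ = w |E|^2 + |F|^2$. Since $\rho \geq 1$, Theorem \ref{theorem:local} will follow from the bound $\mcI(R) \leq C R^{-2}$.

Fix radii $R \leq r < r' \leq 2R$ and a number $0 < \eps \leq \frac{1}{12}$, and put
\[
	d := r' - r, \qquad \ell := \eps d, \qquad \Omega := \{ w \leq 2 \ell^{-2} \}, \qquad B' := \overline{B_{r + 3d/4}} .
\]
No constant $C$ depends on these choices. The set $\Omega$ is the region where $u$ does not concentrate below the length $\ell$.

\subsection{The region without concentration}

The integration by parts in the next lemma is of the kind used in \cite{MO, CLMR} to control vertical derivatives.

\begin{lemma}\label{lemma:far}
We have
\[
	\int_{\Omega \cap B'} N h^{-Q/2} \leq C \ell^2 \mcI(r') + C (R / \ell)^Q .
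\]
\end{lemma}

\begin{proof}
By \eqref{equation:h}, $\dv v = (m + (Q - 2) s) / (2h) \geq w \geq |v|^2$. Testing against $\phi^2$ gives $\int \phi^2 w \leq 4 \int |\nabla \phi|^2$ for every $\phi \in C_c^{\infty}(B_{3R})$, and hence
\begin{equation}\label{equation:w}
	\int_{B_{2R}} w \leq C R^{Q - 2} .
\end{equation}

On $\Omega$ we have $h \geq \frac{1}{2} \ell^2 \rho$. Since $\rho \geq 1$ and $Q \geq 4$, it follows that $\rho^2 h^{-Q/2} \leq C \ell^{-Q}$ there. It remains to estimate the contribution of $|t|^2$ to $N$. Put
\[
	\kappa := (h + \ell^2)^{-Q/2}, \qquad f := (1 + \ell^2 w)^{-1} .
\]
On $\Omega$ we have $\kappa f^2 \geq c \, h^{-Q/2}$. Everywhere,
\begin{equation}\label{equation:weights}
	\kappa \leq h^{-Q/2}, \qquad \kappa h^2 \leq \ell^{4 - Q}, \qquad \ell^2 w f \leq 1, \qquad |p|^2 \leq 4 h^2 w .
\end{equation}
Regard $f$ as a function of $(h, \rho)$, so that $\partial f / \partial \rho = -\ell^2 f^2 / h = -f (1 - f) / \rho$. We have
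\begin{gather*}
	\dv (J_t p) = -m |t|^2 + 2 k \rho s - \ip{\Gamma}{p}, \\
	\ip{\nabla h}{J_t p} = 0, \qquad \ip{\nabla \rho}{J_t p} = \ip{D}{J_t p} - 2 s |t|^2 .
\end{gather*}
So the coefficient of $\kappa |t|^2$ in $-\dv (\kappa f J_t p)$ is $m f - 2 s f (1 - f) / \rho \geq 2 f^2$, and
\[
	-\dv (\kappa f J_t p) \geq 2 \kappa f^2 |t|^2 - 2 k \kappa f \rho s - \kappa f |\Gamma| |p| - \kappa \ell^2 f^2 |D| |t| |p| / h .
\]
By \eqref{equation:weights}, the last three terms are bounded as follows:
\begin{align*}
	\kappa f \rho s &\leq \kappa h^2 w^2 f \leq \ell^{2 - Q} w, \\
	\kappa f |\Gamma| |p| &\leq \kappa \ell^2 |\Gamma|^2 + \kappa \ell^{-2} |p|^2 \leq C \ell^2 \mcQ h^{-Q/2} + C \ell^{2 - Q} w, \\
	\kappa \ell^2 f^2 |D| |t| |p| / h &\leq \tfrac{1}{2} \kappa f^2 |t|^2 + 2 \kappa \ell^4 f^2 w |D|^2 \leq \tfrac{1}{2} \kappa f^2 |t|^2 + 2 \ell^2 \mcQ h^{-Q/2} .
\end{align*}
Choose $\phi \in C_c^{\infty}(B_{r'})$ with $0 \leq \phi \leq 1$, $\phi = 1$ on $B'$ and $|\nabla \phi| \leq C / d \leq C / \ell$. Multiply by $\phi^2$ and integrate by parts. The new term satisfies
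\[
	2 \phi |\nabla \phi| \kappa f |t| |p| \leq \phi^2 \kappa f^2 |t|^2 + C \ell^{2 - Q} w .
\]
Therefore
\[
	\tfrac{1}{2} \int \phi^2 \kappa f^2 |t|^2 \leq C \ell^2 \mcI(r') + C \ell^{2 - Q} \int_{B_{2R}} w,
\]
and the lemma follows from \eqref{equation:w} and $\ell \leq R$.
\end{proof}

\subsection{Cutting off at the centre}

Let $\psi : G \to [0, 1]$ be a smooth function of the gauge that equals $1$ on $B_{r + d/4}$, vanishes outside $B_{r + d/2}$, and satisfies
\[
	|\nabla \psi| \leq C / d, \qquad |T \psi| \leq C / (d R) \leq C / d^2 .
\]
Fix a smooth function $\chi_0 : \bbR \to [0, 1]$ that equals $0$ on $(-\infty, 1]$ and $1$ on $[2, \infty)$. Define
\[
	\chi := \chi_0(\ell^2 w), \qquad \eta := (1 - \chi) \psi + \chi \cdot (\psi \circ \xi) .
\]

\begin{lemma}\label{lemma:cutoff}
The function $\eta$ is smooth and nonnegative, equals $1$ on $B_r$, and is supported in $B'$. It satisfies
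\[
	|\nabla \eta| \leq C \eps N^{-1/2} \mcQ^{1/2} + C d^{-1} 1_{\Omega} .
\]
\end{lemma}

\begin{proof}
On the open set where $w < \ell^{-2}$ we have $\eta = \psi$, and all of the claims hold there. So consider a point $\bx$ where $w \geq \ell^{-2}$, and put $\vartheta := \rho N^{-1/2} \leq 1$. By \eqref{equation:osculating},
\begin{equation}\label{equation:sizes}
	|y| = 2 (s h / N)^{1/2} \leq 2 \vartheta \ell, \qquad |\zeta| \leq \lambda N^{1/2} = \vartheta / w \leq \vartheta \ell^2 .
\end{equation}
Hence $\big| \|\xi\| - \|\bx\| \big| \leq \|(y, \zeta)\| \leq 3 \ell \leq d / 4$. This gives the claims about $B_r$ and $B'$.

We estimate the three terms of
\[
	\nabla \eta = (1 - \chi) \nabla \psi + \chi \nabla (\psi \circ \xi) + (\psi \circ \xi - \psi) \nabla \chi .
\]
The first is at most $C d^{-1} 1_{\Omega}$. For the second, we have $|E| \leq \ell \mcQ^{1/2}$ and $|D|, |F| \leq \mcQ^{1/2}$, and $g^{-1}$ is $N^{-1/2}$ times an orthogonal matrix. So by \eqref{equation:sizes} the quantities in Lemma \ref{lemma:centre} satisfy
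\[
	|M| \leq C \ell N^{-1/2} \mcQ^{1/2}, \qquad |K_a| \leq C \lambda \mcQ^{1/2} \leq C \ell^2 N^{-1/2} \mcQ^{1/2} .
\]
Then \eqref{equation:centre} gives $|\nabla (\psi \circ \xi)| \leq C \eps N^{-1/2} \mcQ^{1/2}$.

For the third term, integrating along the curve $\tau \mapsto \bx \cdot (-\tau y, -\tau \zeta)$ gives
\[
	|\psi \circ \xi - \psi| \leq C (|y| / d + |\zeta| / d^2) \leq C \vartheta \eps .
\]
Also $\nabla \log w = (D + q) / \rho - 2 v$, where $|q| / \rho = |v| / \vartheta$, and $|v| \leq \sqrt{2} / \ell$ on $\Omega$. Hence
\[
	|\nabla \chi| \leq C |\nabla \log w| \, 1_{\Omega} \leq C \rho^{-1} \mcQ^{1/2} + C (\vartheta \ell)^{-1} 1_{\Omega} .
\]
The product of the last two bounds is $C \eps N^{-1/2} \mcQ^{1/2} + C d^{-1} 1_{\Omega}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:local}]
By \eqref{equation:coercive} and Lemma \ref{lemma:cutoff},
\[
	|\nabla \eta| |W| \leq C \eps \mcQ + C d^{-1} N^{1/2} \mcQ^{1/2} 1_{\Omega} \leq C \eps \mcQ + C \eps^{-1} d^{-2} N 1_{\Omega} .
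\]
Integrating by parts and applying Lemma \ref{lemma:far} with $\ell = \eps d$ gives
\[
	\mcI(r) \leq 2 \int \eta \, (\dv_h W) \, h^{-Q/2} \leq 2 \int_{B'} |\nabla \eta| |W| h^{-Q/2} \leq C_1 \eps \, \mcI(r') + C \eps^{-Q - 1} R^Q d^{-Q - 2},
\]
where $C_1$ depends only on $G$. Now fix $\eps$ so that $C_1 \eps \leq 2^{-Q - 3}$, and apply this inequality to consecutive radii $r_j := (2 - 2^{-j}) R$, $j \geq 0$:
\[
	\mcI(r_j) \leq 2^{-Q - 3} \mcI(r_{j + 1}) + C \, 2^{(Q + 2) j} R^{-2} .
\]
Since $h$ is smooth and positive on $\overline{B_{2R}}$, the number $\mcI(2R)$ is finite. Iterating therefore gives $\mcI(R) \leq C R^{-2} \sum_j 2^{-j} \leq C R^{-2}$.
\end{proof}

\section{Examples}\label{section:examples}

\begin{example}[Solutions of one variable]
The divergence formula can be checked by hand on the following local solutions. Let $m = k + 1$, which includes the octonionic case, and let $h = h(x_1)$ solve $h'' = m (1 + 3 s)$. Then $t = 0$, $Y = 0$ and
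\[
	E = (1 + 3 s) \diag(k, -1, \ldots, -1), \qquad F_a = -\rho J_a v, \qquad W = k \rho (1 + 3 s) v .
\]
Both sides of \eqref{equation:divergence} equal
\[
	\frac{k}{2h} \left[ (k + 1)(1 + 9 s) + (27 k + 11) s^2 + (27 k + 3) s^3 \right] .
\]
\end{example}

\begin{example}[A nonexample: Other groups of Heisenberg type]\label{example:nonexample}
The functions \eqref{equation:bubble} solve the Yamabe equation on every group of Heisenberg type, and the formulae displayed before \eqref{equation:bubble-derivatives} remain valid. On a bubble, the tensor \eqref{equation:E-intro} is then $(N \Pi_y - \Pi_{g y}) / (2h)$. If this vanishes for all $y$ and $t$, then $J_a J_t y$ always lies in the span of the vectors $J_{\mu} y$, so the group is of Iwasawa type. On the remaining groups, therefore, $E$ does not vanish on the bubbles, and our argument does not apply.
\end{example}

\subsection{Application: The Harnack inequality}

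We deduce Theorem \ref{theorem:Harnack} from Theorem \ref{theorem:Liouville} by a version of the blow-up method of Schoen and Li \cite{Li}. We use four standard facts.
\begin{itemize}
	\item The fundamental solution $\mcG$ of $-\Delta$ is a positive multiple of $\|\cdot\|^{2 - Q}$ \cite{Kaplan}.
	\item The weak and strong maximum principles hold for $\Delta$ \cite{Bony}.
	\item Positive solutions of $\Delta f + b f = 0$ with $b$ bounded satisfy the local Harnack inequality \cite{CGL}.
	\item Locally bounded sequences of positive solutions of the equations below have subsequences that converge smoothly on compact sets \cite{Folland}.
\end{itemize}
We pass to subsequences without comment. Put $\sigma := (Q + 2) / (Q - 2)$ and $c_0 := \frac{1}{4} m (Q - 2)$. Equation \eqref{equation:Yamabe} is invariant under left translations and under $u \mapsto r^{(Q - 2)/2} u \circ \delta_r$.

\begin{proof}[Proof of Theorem \ref{theorem:Harnack}]
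By scaling we may take $R = 1$. Suppose that $u_j$ are solutions on $B_3$ with $\sup_{B_1} u_j \cdot \inf_{B_2} u_j \to \infty$.

\textit{Step 1: A bubble forms.}
Let $\bx_j$ maximise $(2 - \|\bx\|)^{Q - 2} u_j(\bx)$ on $B_2$. Translate $\bx_j$ to the identity and rescale so that the value there is $1$. The ball of radius $\frac{1}{2} (2 - \|\bx_j\|)$ about $\bx_j$ becomes a ball $B_{R_j}$, on which we obtain solutions $U_j$ with
\[
	U_j(0) = 1, \qquad U_j \leq 2^{Q - 2}, \qquad R_j^{Q - 2} \inf_{B_{R_j}} U_j \geq 2^{2 - Q} \sup_{B_1} u_j \cdot \inf_{B_2} u_j \to \infty .
\]
In particular $R_j \to \infty$. So $U_j$ converges to a positive entire solution $U$, which is a bubble by Theorem \ref{theorem:Liouville}. Put $\beta := c_0 \int U^{\sigma}$ and $U^{(r)} := r^{Q - 2} U \circ \delta_r$. As $r \to \infty$, the functions $-\Delta U^{(r)}$ converge to $\beta$ times the Dirac mass at $0$. By \eqref{equation:bubble}, $U^{(r)} \to \beta \mcG$ in $L^1_{\mathrm{loc}}$ and smoothly away from $0$.

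Fix $A > \sup \|\bx\|^{Q - 2} U(\bx)$, so that $\beta \mcG < A$ on the unit sphere. Let $r_j$ be the least value of $\|\bx\|$ at which $\|\bx\|^{Q - 2} U_j(\bx) = A$. Then $r_j \to \infty$, and the lower bound for $U_j$ shows that $r_j$ exists and that $S_j := R_j / r_j \to \infty$. On $B_{S_j}$ put
\[
	V_j := r_j^{Q - 2} U_j \circ \delta_{r_j}, \qquad \mu_j := -\Delta V_j = c_0 r_j^{-2} V_j^{\sigma} .
\]
Then $V_j \leq A \|\bx\|^{2 - Q}$ on $\overline{B_1}$, with equality at some point of the unit sphere. By dominated convergence, the restriction of $\mu_j$ to $B_1$ converges to $\beta$ times the Dirac mass. Hence $V_j$ converges, in $L^1(B_1)$ and smoothly on compact subsets of $B_1 \setminus \{0\}$, to $\beta \mcG + H$, where $\Delta H = 0$ on $B_1$.

\textit{Step 2: $H(0) = 0$.}
Let $\mcZ$ be the generator of the dilations, and put $\mcZ' := \mcZ + \frac{1}{2} (Q - 2)$. Fix $\phi \in C_c^{\infty}(B_1)$ equal to $1$ near $0$. The field $\mcZ$ has divergence $Q$ and satisfies $[X_i, \mcZ] = X_i$. So for smooth $f$, integration by parts gives the Pohozaev identities
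\begin{align*}
	\int \phi \, (\mcZ' f) \Delta f &= \mcP(f) := \int \left( \tfrac{1}{2} (\mcZ \phi) |\nabla f|^2 - (\mcZ' f) \ip{\nabla \phi}{\nabla f} \right), \\
	\int \phi \, (\mcZ' f) f^{\sigma} &= -\frac{1}{\sigma + 1} \int (\mcZ \phi) f^{\sigma + 1} \qquad (f > 0) .
\end{align*}
Both right-hand sides involve $f$ only on a compact subset of $B_1 \setminus \{0\}$. They give $\mcP(V_j) = O(r_j^{-2})$, and so $\mcP(\beta \mcG + H) = 0$. They also give
\[
	\mcP(U^{(r)} + H) = O(r^{-2}) + \int \phi \, (\mcZ' H) \Delta U^{(r)} \longrightarrow -\tfrac{1}{2} (Q - 2) \beta H(0) \qquad (r \to \infty) .
\]
The left-hand side tends to $\mcP(\beta \mcG + H)$, so $H(0) = 0$.

\textit{Step 3: There is no mass near the unit sphere.}
Choose $\phi_1 \in C_c^{\infty}(B_3)$ with $0 \leq \phi_1 \leq 1$ and $\phi_1 = 1$ on $B_2$. Comparing $V_j$ with the potential of $\phi_1 \mu_j$ by the maximum principle on $B_{S_j}$ gives
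\[
	V_j(\bx) \geq \int \left( \mcG(\bx'^{-1} \bx) - C S_j^{2 - Q} \right) (\phi_1 \mu_j)(\bx') \, d\bx' .
\]
For $\bx \in B_1$ and $\bx' \in B_3$ we have $\mcG(\bx'^{-1} \bx) \geq c$. Passing to the limit therefore gives
\[
	H \geq c \limsup_j \int_{B_2 \setminus B_{1/2}} \mu_j \geq 0 \qquad \text{on } B_1 .
\]
By Step 2 and the strong maximum principle, $H = 0$. Also $\int_{\mathcal{A}_j} U_j^{\sigma} \to 0$, where $\mathcal{A}_j := B_{2 r_j} \setminus \overline{B_{r_j / 2}}$.

\textit{Step 4: The contradiction.}
Let $d_j$ be the gauge distance to the complement of $\mathcal{A}_j$. We claim that $d_j^{(Q - 2)/2} U_j$ is bounded on $\mathcal{A}_j$ uniformly in $j$. If not, let $M_j \leq 2^{Q - 2}$ be the value of $U_j$ at a maximum point of this function. Translating and rescaling there gives solutions that equal $1$ at the identity and are uniformly bounded on balls whose radii tend to infinity. They converge to a positive function, and scaling back gives $\int_{\mathcal{A}_j} U_j^{\sigma} \geq c' / M_j$ for some $c' > 0$ independent of $j$. This contradicts Step 3.

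By the claim, the potentials $c_0 r_j^{-2} V_j^{\sigma - 1}$ are uniformly bounded near the unit sphere. Since $V_j \leq A$ on that sphere, the local Harnack inequality bounds $V_j$ in a neighbourhood of it, and so $V_j$ converges uniformly in a smaller neighbourhood. The limit equals $\beta \mcG$ inside $B_1$, and hence also on the sphere, where $\beta \mcG < A$. But each $V_j$ takes the value $A$ on the sphere, a contradiction.
\end{proof}

\end{document}
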